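\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{defn}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\CC}{\mathbf C}
\newcommand{\HH}{\mathbf H}
\newcommand{\K}{\mathbf K}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\OO}{\mathrm O}
\newcommand{\PL}{\mathrm{PL}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\im}{\operatorname{Im}}

\title{Exotic spheres and projective rational varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Nash's conjecture on rational models, in its smooth projective form, for all Kervaire spheres, for all homotopy spheres of dimension $7$, $8$, $13$ or $16$, for the homotopy $10$-spheres of order $3$, and for the homotopy $15$-spheres that bound parallelizable manifolds.

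Exotic spheres therefore occur as real loci of smooth projective rational varieties in infinitely many dimensions, and such a sphere need not bound a parallelizable manifold. The varieties are defined and rational over $\Q$. They are obtained by regluing two Zariski open subsets of the standard sphere.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the smooth structures carried by rational real varieties. Nash conjectured that every closed connected smooth manifold has a rational real algebraic model \cite{Nash}. For smooth projective varieties this is false. Comessatti's classification excludes orientable surfaces of genus at least $2$, Koll\'ar excluded most $3$-manifolds \cite{Kol98}, and Viterbo excluded negatively curved manifolds of dimension at least $3$ \cite{Kha}. General positive results require a concession: one may drop projectivity in dimension $3$ \cite{Kol02}, or replace the manifold by an iterated blow-up \cite{Mik}.

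These obstructions say nothing about homotopy spheres. As the standard sphere is rational, homotopy spheres test whether the smooth structure alone can prevent a manifold from being rational. We show that for many exotic spheres it does not.

\subsection{Rational exotic spheres}

By a \emph{rational model} of a closed $n$-manifold $M$ we mean a smooth projective $\Q$-variety $X$, birational to $\mathbf P^n$ over $\Q$, whose whole real locus $X(\R)$ is diffeomorphic to $M$. Let $\Theta_n$ be the group of homotopy $n$-spheres, and $bP_{n+1}$ the subgroup of those that bound parallelizable manifolds \cite{KM}.

\begin{thm}\label{thm:main}
The following manifolds have rational models:
\begin{enumerate}
\item the Kervaire sphere of dimension $4k+1$, for every $k\geq 1$;
\item all elements of $\Theta_7\simeq\Z/28$ and of $bP_{16}\simeq \Z/8128$;
\item the exotic spheres of dimensions $8$ and $16$;
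\item the elements of order $3$ in $\Theta_{10}$, and all elements of $\Theta_{13}\simeq\Z/3$.
\end{enumerate}
\end{thm}

The spheres in (1) are exotic unless $4k+1\in\{5,13,29,61,125\}$, by \cite{Browder,HHR}. None of the exotic spheres in (3) and (4) bounds a parallelizable manifold. We have not found a rational model of an exotic sphere in the literature.

Theorem~\ref{thm:main} does not settle Nash's conjecture for all homotopy spheres. For instance, we do not treat the generator of $bP_{12}$, or the spheres with nonzero $\alpha$-invariant.

\subsection{Algebraic plumbing}

Each of these spheres is the boundary of a plumbing of two disk bundles. For (3) and for dimension $10$ this is a theorem of Frank \cite{Frank}, building on Milnor's construction \cite{Milnor}. Such a boundary is obtained by regluing the two halves of
\[
S^{a+b-1}=(D^a\times S^{b-1})\cup(S^{a-1}\times D^b).
\]
We replace the halves by Zariski open subsets and the gluing map by a birational map. Rationality is then automatic. The difficulty is that the glued scheme need not be quasi-projective, or even separated. We overcome it by choosing the two clutching maps so that each preserves the denominator of the other. In some dimensions every plumbing can be treated in this way:

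\begin{thm}\label{thm:plumbings}
Let $(a,b)$ be $(5,4)$, $(7,4)$ or $(9,8)$. The boundary of the plumbing of any linear $D^b$-bundle over $S^a$ with any linear $D^a$-bundle over $S^b$ has a rational model.
\end{thm}

The closest earlier constructions come from Riemannian geometry. Gromoll and Meyer \cite{GM} and Dur\'an, P\"uttmann, and Rigas \cite{DPR} present exotic $7$-spheres as quotients by free group actions. Speran\c ca \cite{Sper} does the same for the Kervaire spheres and for exotic spheres of dimensions $8$ and $10$. The idea of using equivariant representatives of the Hopf and Blakers--Massey classes appears in \cite{DMR,Sper}, and our formulas are rational versions of theirs.

\subsection{Conventions and notation}
\begin{itemize}
\item Varieties are defined over $\Q$, and $X_f$ is the open subset of $X$ where $f$ is invertible.
\item $|x|^2$ is the polynomial $\sum x_i^2$. The same symbol $S^n$ denotes the affine quadric $|x|^2=1$ and its real locus.
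\item For $d\in\{4,8\}$, $\K\simeq\R^d$ is the algebra of quaternions or octonions. For a unit vector $u\in\K$, $L_u$ and $R_u$ are left and right multiplication by $u$. For $q\neq0$ we set $\rho(q)(v)=qv\bar q/|q|^2$.
\end{itemize}

\section{Preliminaries}

This section collects the differential topology that we use. In \S\ref{ssec:plumbing} we describe the boundary of a plumbing, and in \S\ref{ssec:known} we recall which homotopy spheres are known to arise in this way.

\subsection{Plumbing}\label{ssec:plumbing}

\subsubsection{}\label{sssec:M}
Let $a,b\geq 3$, and let $\alpha\colon S^{a-1}\to\SO(b)$ and $\beta\colon S^{b-1}\to\SO(a)$ be smooth maps. Define diffeomorphisms of $S^{a-1}\times S^{b-1}$ by
\[
A(x,y)=(x,\alpha(x)y),\qquad B(x,y)=(\beta(y)x,y).
\]
The same formulas define diffeomorphisms of $S^{a-1}\times D^b$ and $D^a\times S^{b-1}$, respectively. Using them to attach two handles to $D^a\times D^b$, we obtain the plumbing $W(\alpha,\beta)$ of the disk bundles with clutching maps $\alpha$ and $\beta$. Its boundary is
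\[
M(\alpha,\beta)=(D^a\times S^{b-1})\cup_{BA^{-1}}(S^{a-1}\times D^b).
\]
Up to diffeomorphism, it depends only on the homotopy classes of $\alpha$ and $\beta$.

\subsubsection{The Milnor pairing}\label{sssec:pairing}
If $\alpha$ and $\beta$ take values in $\SO(b-1)$ and $\SO(a-1)$, then $M(\alpha,\beta)$ is a homotopy sphere. This defines a bilinear map
\[
\sigma_{p,q}\colon \pi_p\SO(q)\times\pi_q\SO(p)\to\Theta_{p+q+1},\qquad (p,q)=(a-1,b-1).
\]
It has a second description. Represent $\alpha$ and $\beta$ by compactly supported maps on $\R^p$ and $\R^q$, and define $A$ and $B$ on $\R^p\times\R^q$ as above. The commutator $[A,B]$ has compact support, and up to a universal sign its twisted sphere is $\sigma_{p,q}(\alpha,\beta)$. See \cite{Milnor,Lawson}.

\subsubsection{Multiplication maps}\label{sssec:LR}
Let $d\in\{4,8\}$. The classes of $L$ and $R$ form a basis of $\pi_{d-1}\SO(d)$. For $m>d$, they map to opposite generators of $\pi_{d-1}\SO(m)\simeq\Z$. Hence $\rho=LR^{-1}$ maps to twice a generator. Note that $\rho$ takes values in $\SO(\im\K)=\SO(d-1)$.

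\subsection{Homotopy spheres as boundaries of plumbings}\label{ssec:known}

\subsubsection{}\label{sssec:kervaire}
By definition, the Kervaire sphere of dimension $4k+1$ is the boundary of the plumbing of two copies of the tangent disk bundle of $S^{2k+1}$. Let $s_x$ be the reflection in the hyperplane $x^\perp$, and let $e$ be a coordinate vector. Then $x\mapsto s_xs_e$ is a clutching map for the tangent bundle \cite[\S23]{Steenrod}.

\begin{thm}[Wall \cite{Wall}]\label{thm:wall}
Let $d\in\{4,8\}$, and let $W$ be a compact $(d-1)$-connected $2d$-manifold whose boundary is a homotopy sphere. Let $\chi\in H^d(W)$ be the class that assigns to an embedded $d$-sphere its stable normal bundle in $\pi_{d-1}\SO\simeq\Z$. Then
\[
\partial W=\tfrac18\bigl(\operatorname{sign}(W)-\chi^2\bigr)\,\Sigma,
\]
where $\Sigma$ is Milnor's generator of $bP_{2d}$.
\end{thm}

\begin{thm}[Frank \cite{Frank}]\label{thm:frank}
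The images of $\sigma_{4,3}$ and $\sigma_{8,7}$ contain the nonzero elements of $\Theta_8\simeq\Z/2$ and $\Theta_{16}\simeq\Z/2$. The image of $\sigma_{6,3}$ contains an element of order $3$ of $\Theta_{10}\simeq\Z/6$.
\end{thm}

\section{Rational models of plumbings}

In \S\ref{ssec:gluing} we give a condition under which regluing an affine variety produces an affine variety. In \S\ref{ssec:admissible} we turn it into a condition on a pair of clutching maps.

\subsection{Regluing}\label{ssec:gluing}

\begin{lem}\label{lem:gluing}
Let $V$ be a smooth affine $\Q$-rational variety with compact real locus, and let $f,g$ be nonzero regular functions on $V$ with no common real zero. Let $\Phi$ be an automorphism of $V_{fg}$ such that $\Phi^*f=f$ and $\Phi^*g=g$. Then
\[
V_f(\R)\cup_\Phi V_g(\R)
\]
is a closed manifold, and it has a rational model.
\end{lem}

\begin{proof}
The open subset $V_{f^2+g^2}$ contains all real points of $V$, and its intersection with $V_{fg}$ is stable under $\Phi$. We may therefore assume that $f^2+g^2$ is invertible. Then $(f,g)$ is a morphism from $V$ to the affine scheme
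\[
T=\Spec\Q[u,v,(u^2+v^2)^{-1}]=T_u\cup T_v,
\]
and $\Phi$ is an automorphism over $T_{uv}$. The scheme $U=V_f\cup_\Phi V_g$ thus maps to $T$, and the preimages of $T_u$ and $T_v$ are $V_f$ and $V_g$. These are affine, so $U\to T$ is an affine morphism and $U$ is affine. It is smooth, irreducible, and birational to $V$.

The real locus of $U$ is the manifold in the statement. It is compact, being covered by the compact sets
\[
\{|f|\geq|g|\}\subset V_f(\R)\quad\text{and}\quad\{|g|\geq|f|\}\subset V_g(\R).
\]
By resolution of singularities, $U$ is a dense open subset of a smooth projective variety $X$. Since $X$ is smooth, the real points of a proper closed subvariety are nowhere dense in $X(\R)$. So $U(\R)$ is both dense and closed in $X(\R)$, and the two are equal.
\end{proof}

\subsection{Admissible pairs}\label{ssec:admissible}

\begin{defn}\label{def:admissible}
A pair of maps
\[
\alpha\colon\R^a\setminus0\to\SO(b),\qquad\beta\colon S^{b-1}\to\SO(a)
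\]
is \emph{admissible} if there exist a polynomial $D\in\Q[x_1,\dots,x_a]$, whose only real zero is the origin, and a matrix $\epsilon\in\SO(a,\Q)$, such that:
\begin{enumerate}
\item the entries of $\alpha$ lie in $\Q[x,D^{-1}]$, and those of $\beta$ are polynomials over $\Q$;
\item $D(\beta(u)x)=D(x)$ for all $u\in S^{b-1}$ and $x\in\R^a$;
\item $\beta(-u)=\beta(u)\epsilon$ and $\alpha(\epsilon x)=\alpha(x)$.
\end{enumerate}
\end{defn}

We write $M(\alpha,\beta)$ for the manifold associated with $\alpha|_{S^{a-1}}$ and $\beta$. The radial extension $y\mapsto\beta(y/|y|)$ involves a square root, and the role of condition (3) is to remove it from the gluing map.

\begin{prop}\label{prop:admissible}
If $(\alpha,\beta)$ is admissible, then $M(\alpha,\beta)$ has a rational model.
\end{prop}

\begin{proof}
Let $V$ be the sphere $|x|^2+|y|^2=1$ in $\mathbf A^a\times\mathbf A^b$, and put $f=|y|^2$ and $g=D(x)$. These functions have no common real zero. Let $\tilde V\to V_{fg}$ be the \'etale double cover defined by $r^2=|y|^2$, with deck transformation $\iota\colon r\mapsto-r$. Set
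\begin{align*}
A(x,y,r)&=(x,\alpha(x)y,r),\\
B(x,y,r)&=(\beta(y/r)x,y,r),\\
E(x,y,r)&=(\epsilon x,y,r).
\end{align*}
Real points are Zariski dense in $\mathbf A^a\times S^{b-1}$. Hence the orthogonality of $\alpha$ and $\beta$ and the identities (2) and (3) hold as identities of regular functions. In particular $\epsilon=\beta(u)^{-1}\beta(-u)$ preserves $D$. It follows that $A$, $B$, $E$ are automorphisms of $\tilde V$ that preserve $|x|^2$, $f$, and $g$. Their inverses are obtained by transposing the matrices.

By (3), we have
\[
\iota A\iota=A,\qquad \iota B\iota=BE,\qquad EA=AE.
\]
Therefore $\Phi=BA^{-1}B^{-1}$ satisfies
\[
\iota\Phi\iota=BEA^{-1}E^{-1}B^{-1}=\Phi,
\]
and it descends to an automorphism of $V_{fg}$ that preserves $f$ and $g$. By Lemma~\ref{lem:gluing}, the manifold $N=V_f(\R)\cup_\Phi V_g(\R)$ has a rational model.

It remains to identify $N$. We have $V_f(\R)=\{y\neq0\}$ and $V_g(\R)=\{x\neq0\}$, and on real points we may compute $\Phi$ with $r=|y|$. Since $\Phi$ preserves $|x|$ and $|y|$, we can cut $N$ along $|x|=|y|$. This gives $N=C_1\cup_\Phi C_2$, where
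\[
C_1=\{|x|\leq|y|\}\simeq D^a\times S^{b-1},\qquad C_2=\{|x|\geq|y|\}\simeq S^{a-1}\times D^b.
\]
As $y\neq0$ on $C_1$, the formula for $B$ defines a diffeomorphism of all of $C_1$. Hence $N$ is diffeomorphic to
\[
C_1\cup_{\Phi B}C_2=C_1\cup_{BA^{-1}}C_2.
\]
This is the manifold of \ref{sssec:M} for the maps $x\mapsto\alpha(x/\sqrt2)$ and $\beta$. The first of these is homotopic to $\alpha|_{S^{a-1}}$, so $N\simeq M(\alpha,\beta)$.
\end{proof}

\begin{rem}\label{rem:group}
Fix $\beta$, $D$, and $\epsilon$. The maps $\alpha$ satisfying Definition~\ref{def:admissible} form a group under pointwise multiplication. Their homotopy classes therefore form a subgroup of $\pi_{a-1}\SO(b)$.
\end{rem}

\section{Admissible clutching maps}

We now prove Theorems \ref{thm:main} and \ref{thm:plumbings} by exhibiting admissible pairs. In \S\ref{ssec:bP} the denominator is $|x|^2$. The remaining cases, in \S\ref{ssec:hopf} and \S\ref{ssec:BM}, use denominators that are invariant only under a subgroup of $\SO(a)$, and we choose $\beta$ inside that subgroup.

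\subsection{Spheres that bound parallelizable manifolds}\label{ssec:bP}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
Take $a=b=2k+1$, $\alpha(x)=s_xs_e$, and $\beta(u)=s_us_e$. Since
\[
s_x(v)=v-\frac{2\langle x,v\rangle}{|x|^2}\,x,
\]
this pair is admissible with $D=|x|^2$ and $\epsilon=1$. By \ref{sssec:kervaire}, $M(\alpha,\beta)$ is the Kervaire sphere, and Proposition~\ref{prop:admissible} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
Take $a=b=d\in\{4,8\}$, $\alpha=\rho$, and $\beta=\rho^m$ with $m\geq0$. This pair is admissible with $D=|x|^2$ and $\epsilon=1$.

Both bundles have Euler number zero, since $\rho$ fixes $1\in\K$. So the intersection form of $W(\alpha,\beta)$ is the hyperbolic plane on the two core spheres. By \ref{sssec:LR}, $\chi$ takes the values $\pm2$ and $\pm2m$ on these spheres. Hence the signature is $0$ and $\chi^2=\pm8m$, and Theorem~\ref{thm:wall} gives $M(\alpha,\beta)=\mp m\Sigma$. These spheres exhaust $bP_{2d}$. Finally, $\Theta_7=bP_8$.
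\end{proof}

\subsection{Dimensions 8 and 16}\label{ssec:hopf}

\subsubsection{}
Let $d\in\{4,8\}$ and $(a,b)=(d+1,d)$. Write $x=(t,z)\in\R\times\K$, and put
\[
D=t^2+|z|^4.
\]
Using the standard coordinates, we write $z=(z_0,z')\in\CC\times\CC^{d/2-1}$ and identify $\im\K$ with $\R\times\CC^{d/2-1}$. The quadratic map
\[
H\colon\K\to\im\K,\qquad H(z)=(|z_0|^2-|z'|^2,\ 2z_0z'),
\]
satisfies $|H(z)|=|z|^2$. Define
\[
h(t,z)=\bigl(t+H(z)\bigr)\bigl(|z|^2+it\bigr)^{-1}\in\K,\qquad
\tau(t,z)=1-\frac{2zz^*}{|z|^2+it}\in \mathrm M_{d/2}(\CC).
\]
Then $|h|=1$. The matrix $\tau$ is the identity on $z^\perp$ and multiplies $z$ by $(it-|z|^2)/(it+|z|^2)$, so it lies in $\mathrm U(d/2)\subset\SO(d)$. Both maps have real coordinates in $\Q[x,D^{-1}]$, and both are invariant under $z\mapsto-z$.

\begin{lem}\label{lem:generators}
The group $\pi_d\SO(d)$ is generated by the classes of $L_h$, $R_h$, and $\tau$.
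\end{lem}

\begin{proof}
We first identify these classes. On the unit sphere, $H$ is the Hopf construction on the scalar multiplication $S^1\times S^{d-3}\to S^{d-3}$. Its suspension $t+H(z)$ therefore represents $(d/2-1)\eta=\eta$ in $\pi_d(S^{d-1})\simeq\Z/2$. The factor $|z|^2+it$ does not change the class, since it takes values in a punctured closed half-plane, which is contractible. Thus $L_h$ and $R_h$ represent $L\circ\eta$ and $R\circ\eta$. By \ref{sssec:LR}, they generate the subgroup
\[
\Gamma=\pi_{d-1}\SO(d)\circ\eta\subset\pi_d\SO(d).
\]
On $S^d$, the map $\tau$ is the complex reflection with axis $z$ whose eigenvalue goes once around the circle as $t$ goes from $-1$ to $1$. Up to sign, this is the characteristic map of $\mathrm U(d/2+1)\to S^{d+1}$ \cite[\S24]{Steenrod}. So its image in $\pi_d\SO(d+1)$ is, up to sign, the class of the tangent bundle of $S^{d+1}$.

Now consider the maps
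\[
\pi_d\SO(d)\to\pi_d\SO(d+1)\to\pi_d\SO.
\]
We have $\pi_4\SO=0$ and $\pi_8\SO=\pi_7\SO\circ\eta$, so $\Gamma$ surjects onto the last group. The kernel of the second map is generated by the tangent bundle of $S^{d+1}$, hence by the image of $\tau$. The kernel of the first map is the image of $\partial\colon\pi_{d+1}(S^d)\to\pi_d\SO(d)$. It is generated by $\partial(\mathrm{id})\circ\eta$, which lies in $\Gamma$. Hence $\Gamma$ and $\tau$ generate $\pi_d\SO(d)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:plumbings} for $(a,b)=(d+1,d)$]
By \ref{sssec:LR}, every class in $\pi_{d-1}\SO(d+1)$ is represented, for some $m\geq0$, by one of the maps
\[
\beta(u)(t,z)=(t,L_u^mz),\qquad\beta(u)(t,z)=(t,R_u^mz).
\]
These maps are polynomial, preserve $D$, and satisfy $\beta(-u)=\beta(u)\epsilon$ with $\epsilon(t,z)=(t,(-1)^mz)$. Each of $L_h$, $R_h$, and $\tau$ thus forms an admissible pair with $\beta$. By Lemma~\ref{lem:generators} and Remark~\ref{rem:group}, so does some representative of every class in $\pi_d\SO(d)$. We conclude by Proposition~\ref{prop:admissible}.
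\end{proof}

Together with Theorem~\ref{thm:frank}, this proves Theorem~\ref{thm:main}(3).

\subsection{Dimensions 10 and 13}\label{ssec:BM}

\subsubsection{}\label{sssec:BM}
For $(p,w)\in\im\HH\times\HH=\R^7$, put
\[
Q(p,w)=|w|^4-|p|^2+2wp\bar w,\qquad \Delta(p,w)=|w|^4+|p|^2.
\]
The quaternion $wp\bar w$ is imaginary, of norm $|w|^2|p|$. Hence $|Q|=\Delta$, and we obtain a map
\[
\omega=Q/\Delta\colon\R^7\setminus0\to S^3.
\]
On the join $S^6=S^2*S^3$, it has the form
\[
\omega=\cos\theta+\sin\theta\cdot\rho(w)\bigl(p/|p|\bigr),
\]
where $\theta$ increases from $0$ at $p=0$ to $\pi$ at $w=0$. So $\omega$ is the Hopf construction on the conjugation action of $S^3$ on $S^2$. This is the Blakers--Massey class, which generates $\pi_6(S^3)\simeq\Z/12$; see \cite{DMR}.

\begin{proof}[Proof of Theorem~\ref{thm:plumbings} for $(a,b)=(7,4)$]
Every class in $\pi_3\SO(7)$ is represented by a map $\beta$ such that $\beta(u)$ fixes $p$ and acts on $w$ by $L_u^m$ or $R_u^m$, with $m\geq0$. Take $D=\Delta$ and $\epsilon(p,w)=(p,(-1)^mw)$. As $\omega$ is even in $w$, the pairs $(L_\omega,\beta)$ and $(R_\omega,\beta)$ are admissible. The universal cover of $\SO(4)$ is $S^3\times S^3$, so $L_\omega$ and $R_\omega$ generate $\pi_6\SO(4)$. We conclude by Remark~\ref{rem:group} and Proposition~\ref{prop:admissible}.
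\end{proof}

\subsubsection{}
To pass from dimension $10$ to dimension $13$, we precompose with $\omega$ in the variables that $\beta$ leaves fixed. The effect on the Milnor pairing is computed by the following standard argument; compare \cite{Lawson,CS}. We write $\Sigma^j$ for $j$-fold suspension.

\begin{lem}\label{lem:13}
The element $\sigma_{9,3}(\rho\circ\omega\circ\Sigma^3\omega,\rho)$ generates $\Theta_{13}\simeq\Z/3$.
\end{lem}

\begin{proof}
The class $\rho\circ\omega$ generates $\pi_6\SO(3)$, and $\rho$ is twice a generator of $\pi_3\SO(6)$. By Theorem~\ref{thm:frank} and bilinearity,
\[
\xi=\sigma_{6,3}(\rho\circ\omega,\rho)
\]
has order $3$ in $\Theta_{10}\simeq\Z/6$.

Fix a compactly supported representative $\R^3\to\SO(3)$ of $\rho$. The commutator construction of \ref{sssec:pairing} on $\R^3\times\R^3$ then defines the first of the pointed maps
\[
\Omega^3\SO(3)\to\Diff_c(\R^6)\to\Omega^7(\PL/\OO).
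\]
The second comes from smoothing theory. On $\pi_j$, it sends a family of diffeomorphisms to the twisted sphere of the resulting diffeomorphism of $\R^j\times\R^6$, under the identification $\pi_{j+7}(\PL/\OO)\simeq\Theta_{j+7}$ \cite[\S2]{CS}. The composite therefore induces $\pm\sigma_{j+3,3}(-,\rho)$ on $\pi_j$. Since it is a map of spaces, it commutes with precomposition by $\omega\in\pi_6(S^3)$. So the element in the statement is $\pm\xi\circ\Sigma^7\omega\in\pi_{13}(\PL/\OO)$.

We show that its image in $\pi_{13}(\mathrm G/\OO)$ is nonzero. The map $\Theta_{10}\to\pi_{10}(\mathrm G/\OO)$ is injective, because $bP_{11}=0$. As $\pi_9\SO\simeq\Z/2$, the image of $\xi$ lifts to an element of order $3$ of $\pi_{10}(\mathrm G)=\pi_{10}^s$, that is, to $\pm\beta_1$. The $3$-primary component of $\omega$ stabilizes to $\pm\alpha_1\in\pi_3^s$, and $\alpha_1\beta_1$ generates $\pi_{13}^s\simeq\Z/3$ \cite[Chapter XIII]{Toda}. Finally, $\pi_{13}(\mathrm G)\to\pi_{13}(\mathrm G/\OO)$ is injective, because $\pi_{13}\SO=0$.
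\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(4)]
Opposite elements of $\Theta_n$ have the same underlying manifold. It thus suffices to find a rational model for one element of order $3$ in each of $\Theta_{10}$ and $\Theta_{13}$. In dimension $10$, this follows from Theorem~\ref{thm:frank} and the case $(7,4)$ of Theorem~\ref{thm:plumbings}.

In dimension $13$, let $(a,b)=(10,4)$ and write $x=(p,s)\in\im\HH\times\R^7$. Set
\[
\alpha(p,s)=\rho\bigl(\omega(p,Q(s))\bigr),\qquad \beta(u)(p,s)=(\rho(u)p,s),
\]
and
\[
D=\Delta(p,Q(s))=\Delta(s)^4+|p|^2,\qquad\epsilon=1.
\]
The only real zero of $D$ is the origin, and the entries of $\alpha$ lie in $\Q[x,D^{-1}]$. The map $\beta$ is an even polynomial map that preserves $D$. So $(\alpha,\beta)$ is admissible.

The map $(p,s)\mapsto(p,Q(s))$ from $\R^{10}\setminus0$ to $\R^7\setminus0$ represents $\pm\Sigma^3\omega$. By Lemma~\ref{lem:13}, $M(\alpha,\beta)$ generates $\Theta_{13}$, and by Proposition~\ref{prop:admissible} it has a rational model.
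\end{proof}

{\small
\begin{thebibliography}{DMR04}

\bibitem[Bro69]{Browder} W. Browder, \emph{The Kervaire invariant of framed manifolds and its generalization}, Ann. of Math. \textbf{90} (1969).

\bibitem[CS13]{CS} D. Crowley and T. Schick, \emph{The Gromoll filtration, KO-characteristic classes and metrics of positive scalar curvature}, Geom. Topol. \textbf{17} (2013).

\bibitem[DMR04]{DMR} C. E. Dur\'an, A. Mendoza, and A. Rigas, \emph{Blakers--Massey elements and exotic diffeomorphisms of $S^6$ and $S^{14}$ via geodesics}, Trans. Amer. Math. Soc. \textbf{356} (2004).

\bibitem[DPR10]{DPR} C. E. Dur\'an, T. P\"uttmann, and A. Rigas, \emph{An infinite family of Gromoll--Meyer spheres}, Arch. Math. \textbf{95} (2010).

\bibitem[Fra68]{Frank} D. L. Frank, \emph{An invariant for almost-closed manifolds}, Bull. Amer. Math. Soc. \textbf{74} (1968).

\bibitem[GM74]{GM} D. Gromoll and W. Meyer, \emph{An exotic sphere with nonnegative sectional curvature}, Ann. of Math. \textbf{100} (1974).

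\bibitem[HHR16]{HHR} M. A. Hill, M. J. Hopkins, and D. C. Ravenel, \emph{On the nonexistence of elements of Kervaire invariant one}, Ann. of Math. \textbf{184} (2016).

\bibitem[KM63]{KM} M. Kervaire and J. Milnor, \emph{Groups of homotopy spheres. I}, Ann. of Math. \textbf{77} (1963).

\bibitem[Kha02]{Kha} V. Kharlamov, \emph{Vari\'et\'es de Fano r\'eelles (d'apr\`es C. Viterbo)}, S\'eminaire Bourbaki, Ast\'erisque \textbf{276} (2002).

\bibitem[Kol98]{Kol98} J. Koll\'ar, \emph{The Nash conjecture for threefolds}, Electron. Res. Announc. Amer. Math. Soc. \textbf{4} (1998).

\bibitem[Kol02]{Kol02} J. Koll\'ar, \emph{The Nash conjecture for nonprojective threefolds}, Contemp. Math. \textbf{312} (2002).

\bibitem[Law73]{Lawson} T. Lawson, \emph{Remarks on the pairings of Bredon, Milnor, and Milnor--Munkres--Novikov}, Indiana Univ. Math. J. \textbf{22} (1973).

\bibitem[Mik97]{Mik} G. Mikhalkin, \emph{Blowup equivalence of smooth closed manifolds}, Topology \textbf{36} (1997).

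\bibitem[Mil59]{Milnor} J. Milnor, \emph{Differentiable structures on spheres}, Amer. J. Math. \textbf{81} (1959).

\bibitem[Nas52]{Nash} J. Nash, \emph{Real algebraic manifolds}, Ann. of Math. \textbf{56} (1952).

\bibitem[Spe16]{Sper} L. D. Speran\c ca, \emph{Pulling back the Gromoll--Meyer construction and models of exotic spheres}, Proc. Amer. Math. Soc. \textbf{144} (2016).

\bibitem[Ste51]{Steenrod} N. Steenrod, \emph{The topology of fibre bundles}, Princeton University Press, 1951.

\bibitem[Tod62]{Toda} H. Toda, \emph{Composition methods in homotopy groups of spheres}, Princeton University Press, 1962.

\bibitem[Wal62]{Wall} C. T. C. Wall, \emph{Classification of $(n-1)$-connected $2n$-manifolds}, Ann. of Math. \textbf{75} (1962).

\end{thebibliography}
}

\end{document}
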